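\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defi}[lem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Ds}{\mathcal D_\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\newcommand{\head}[1]{\medskip\noindent\underline{#1}\ }

\begin{document}
\title[Uniqueness for inhomogeneous flows with vacuum]{Uniqueness of finite-energy weak solutions for two-dimensional incompressible viscous flows with arbitrary vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
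Lions constructed global finite-energy weak solutions of the inhomogeneous incompressible Navier--Stokes equations and asked whether they are unique. In two dimensions this is known for densities bounded away from zero. With vacuum, the available results need additional regularity of the data or of the solutions. We prove uniqueness for \emph{every bounded nonnegative initial density that is not identically zero and every initial momentum of finite energy}, in the plane, on the torus and in smooth bounded domains. The energy inequality is not assumed: every weak solution satisfies the energy equality and is strong for positive times. As an application, a Lipschitz density patch in the plane keeps a boundary of finite length for all time, whatever the finite-energy initial velocity.
\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the inhomogeneous incompressible Navier--Stokes system
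\begin{equation}\label{INS}\tag{INS}
\left\{\begin{aligned}
&\partial_t\rho+\dv(\rho u)=0,\\
&\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla P=\nu\Delta u,\\
&\dv u=0,
\end{aligned}\right.
\end{equation}
for the density $\rho$, the velocity $u$ and the pressure $P$ of a fluid with constant viscosity $\nu>0$. The fluid domain $\Omega$ is the plane $\R^2$, the torus $\T^2$, or a smooth bounded connected open subset of $\R^2$, in which case $u=0$ on $\partial\Omega$. We prescribe $\rho|_{t=0}=\rho_0$ and $\rho u|_{t=0}=\rho_0u_0$, and assume only that
\begin{equation}\label{data}
0\le\rho_0\in L^\infty(\Omega),\qquad \rho_0\not\equiv0,\qquad \sqrt{\rho_0}\,u_0\in L^2(\Omega).
\end{equation}
Rescaling time and density, we may and do take $\nu=1$ and $\rho_0\le1$.

Lions \cite[p.~31]{PLL} left open the uniqueness of weak solutions, even in two dimensions. He also asked \cite[p.~34]{PLL} what happens to the boundary of a patch of fluid surrounded by vacuum. Theorems \ref{A} and \ref{B} below settle the first question for the two-dimensional system \eqref{INS}. Theorem \ref{C} concerns the second.

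\subsection{A brief state of the art}\leavevmode

\head{Finite-energy weak solutions.}
Global weak solutions with vacuum go back to Simon \cite{Si} and Lions \cite{PLL}. Let $\Ds$ be the space of smooth divergence-free fields with compact support in $\Omega$.

\begin{defi}\label{def}
A pair $(\rho,u)$ is a \emph{weak solution} on $(0,T)$ if $0\le\rho\in L^\infty((0,T)\times\Omega)$, $u\in L^2(0,T;H^1_\loc)$ (with $u\in L^2(0,T;H^1_0)$ in a bounded domain), $\dv u=0$,
\[
\sqrt\rho\,u\in L^\infty(0,T;L^2),\qquad \nabla u\in L^2(0,T;L^2),
\]
the continuity equation holds in the sense of distributions with initial value $\rho_0$, and
\begin{equation}\label{weak}
\int_0^T\!\!\int\rho u\cdot(\partial_t\phi+u\cdot\nabla\phi)-\nabla u:\nabla\phi\,dx\,dt=-\int\rho_0u_0\cdot\phi(0)\,dx
\end{equation}
for every divergence-free $\phi\in C_c^\infty([0,T)\times\Omega)$.
\end{defi}

The solutions of Lions belong to this class. They satisfy in addition the energy inequality, which we do not require.

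\head{Uniqueness without vacuum.}
The theory of strong solutions starts with Ladyzhenskaya and Solonnikov \cite{LS}. For densities that are merely bounded above and below, see \cite{PZZ,D25}. Hao, Shao, Wei and Zhang \cite{H2} proved that Lions' solutions in $\R^2$ are unique if $\inf\rho_0>0$; see also \cite{Sk,CDSV}. Wang \cite{Wa} recently obtained the same result in bounded domains.

\head{Uniqueness with vacuum.}
Danchin and Mucha \cite{DM} constructed unique strong solutions on the torus and in bounded domains for any bounded density and $u_0\in H^1$. Prange and Tan \cite[Theorem A]{PT} treated the plane. They assume $\nabla u_0\in L^2$ and one of three conditions on the vacuum set. For far-field vacuum they also need a compatibility condition, and their uniqueness class involves weighted bounds. In \cite{H1}, Lions' solutions are shown to be unique when $u_0\in H^1(\R^2)$ and $\rho_0$ either has compact support or has uniformly positive mass on all discs of some fixed radius.

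At critical regularity, solutions that are strong for $t>0$ exist for any bounded density and any divergence-free $u_0\in L^2$ \cite{H2,Wa}. The uniqueness results we know of concern the case $\rho_0=\mathbf 1_D$, with $D\subset\R^2$ a bounded Lipschitz domain. \v Skondri\'c and Violini \cite{SV} treated $u_0\in\dot B^0_{2,1}$. Violini \cite{Vi} reached $u_0\in L^2$, with uniqueness among solutions that satisfy a hierarchy of time-weighted higher-order estimates. The case of general densities with vacuum is recorded as open in \cite{Wa}.

\subsection{Main results}
Let $\Pi$ be the orthogonal projection of $L^2(\rho_0\,dx)$ onto the closure of $\Ds$. The identity \eqref{weak} depends on $u_0$ only through $\Pi u_0$. One has $\Pi u_0=u_0$ if $u_0$ is a divergence-free field in $L^2(\R^2)$, or a divergence-free field with $\nabla u_0\in L^2(\R^2)$ (Proposition \ref{dens}). Writing $\|\cdot\|$ for the $L^2$ norm, set
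\[
E_0=\|\sqrt{\rho_0}\,\Pi u_0\|^2,\qquad
K(\tau)=\inf_{\phi\in\Ds}\big(\|\sqrt{\rho_0}(\Pi u_0-\phi)\|+\tau\|\nabla\phi\|\big)\le E_0^{1/2}.
\]

\begin{thma}[existence and uniqueness in the plane]\label{A}
Let $\Omega=\R^2$ and assume \eqref{data}. For every $T>0$, system \eqref{INS} has exactly one weak solution on $(0,T)$. The resulting global solution satisfies $\sqrt\rho\,u\in C([0,\infty);L^2)$ and
\begin{equation}\label{energy}
\|\sqrt\rho\,u(t)\|^2+2\int_0^t\|\nabla u\|^2\,ds=E_0\qquad(t\ge0).
\end{equation}
Moreover, with $\dot u=\partial_tu+u\cdot\nabla u$ and a constant $C$ depending only on $E_0$, for all $T>0$,
\begin{multline}\label{reg}
\sup_{t<T}\Big(t\|\nabla u\|^2+t^2\|(\sqrt\rho\,\dot u,\nabla^2u)\|^2\Big)\\
+\int_0^T\Big(\|\nabla u\|^2+t\|(\sqrt\rho\,\dot u,\nabla^2u,\nabla P)\|^2+t^2\|\nabla\dot u\|^2\Big)dt\le CK(\sqrt T)^2
\end{multline}
and
\begin{equation}\label{lip}
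\int_0^Tt\|\nabla u\|_\infty^2\,dt\le CK(\sqrt T)^2.
\end{equation}
\end{thma}

\begin{thma}[the torus and bounded domains]\label{B}
Let $\Omega$ be $\T^2$ or a smooth bounded domain, and assume \eqref{data}. For every $T>0$, system \eqref{INS} has exactly one weak solution on $(0,T)$. It satisfies $\sqrt\rho\,u\in C([0,\infty);L^2)$, \eqref{energy} and \eqref{reg}, with $C$ depending on $E_0$ and $\Omega$.
\end{thma}

The density is transported by the flow $X_t$ of $u$. The next result therefore applies to patches, to vacuum bubbles, and to any other interface of $\rho_0$.

\begin{thma}[evolution of interfaces]\label{C}
Let $(\rho,u)$ be the solution of Theorem \ref{A} and let $t>0$.
\begin{enumerate}
\item[(i)] $X_t$ is a homeomorphism and $\nabla X_t-I\in L^q(\R^2)$ for all $q\in[2,\infty)$. If $D$ is a bounded Lipschitz domain, then the boundary of $X_t(D)$ has finite length.
\item[(ii)] If $K(\tau)=O(\tau^s)$ as $\tau\to0$ for some $s\in(0,1]$, then $X_t$ is a bi-Lipschitz diffeomorphism of class $C^{1,\gamma}_\loc$ for all $\gamma\in(0,s)$. In particular it preserves $C^{1,\gamma}$ boundaries.
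\end{enumerate}
\end{thma}

\subsection{Remarks on the main results}\leavevmode

\head{What is new.}
The main point is uniqueness. Compared with \cite[Theorem A]{PT} and \cite{H1}, we remove the assumption $\nabla u_0\in L^2$ and every condition on the vacuum set. Compared with \cite{Vi}, the density is arbitrary and uniqueness holds among all weak solutions. The a priori estimates behind \eqref{reg} and \eqref{lip} are those of \cite{LSZ,H1,H2}.

The finiteness of the length in Theorem \ref{C}(i) answers a question raised in \cite{Vi}. There the boundary of a patch was shown to keep Hausdorff dimension one, by extending the estimates of Chemin and Lerner \cite{CL}. The hypothesis of (ii) holds for divergence-free $u_0\in H^s$, and with $s=1$ for divergence-free $u_0$ with $\nabla u_0\in L^2$. For patches and bubbles, results of type (ii) are in \cite{PT,H1,SV}; here the density is arbitrary.

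\head{Scope.}
The condition $\rho_0\not\equiv0$ is necessary in $\R^2$ and $\T^2$, since for $\rho=0$ any $u=c(t)$ is a solution. We do not treat three dimensions or density-dependent viscosities. We also do not decide whether a patch stays Lipschitz when the velocity only has finite energy.

\subsection{Main difficulties and strategy}\leavevmode

\head{Comparing two solutions.}
The usual energy estimate for the difference $\delta u$ of two velocities needs Ladyzhenskaya's inequality with $\|\sqrt\rho\,\delta u\|$ in place of $\|\delta u\|$. This inequality fails in the presence of vacuum. We compare instead the two velocities of the same fluid particle, an idea that goes back to Hoff \cite{Ho} and underlies the Lagrangian method of \cite{DM}. Our flows need not be Lipschitz, so we do not pass to Lagrangian coordinates. We pull one solution back by the relative flow $\Psi=X_u\circ X_v^{-1}$, which makes the two densities equal.

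The pulled-back velocity is not divergence-free and must be corrected. The key observation is that the divergence and the curl of the material derivative of the corrector are sums of Jacobians. Wente's inequality then bounds this derivative in $L^2$, with no reference to the density. The lack of a Lipschitz bound on $\Psi$ costs a logarithm, which is absorbed by the method of Yudovich \cite{Yu}.

\head{Regularity of weak solutions.}
The comparison needs some smoothness of both solutions. We obtain it by viewing a weak solution as the solution of a linear problem and proving that this problem has only one solution. The duality argument uses the backward system of \cite{PT}.

\head{Vacuum at infinity.}
In the plane $u$ need not belong to any $L^p$ space, and it is not clear that it can be used as a test function. Proposition \ref{dens} shows that $\Ds$ is dense in the energy space for every bounded density. Its proof truncates the pressure along its level sets.

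\subsection{Notation}
We write $\|\cdot\|_p$ for the $L^p$ norm and $L^pL^q$ for $L^p(0,T;L^q)$. The kernel $\eta_\eps$ is a standard mollifier in space. We set $(\nabla f)_{ij}=\partial_jf^i$ and use the Frobenius norm for matrices. For a divergence-free field $b$, $D_bh=\partial_th+\dv(bh)$ in the sense of distributions, and $X_b$ is the flow of $b$. For scalars, $\{f,g\}=\partial_1f\partial_2g-\partial_2f\partial_1g$. For vector fields,
\[
J(f,g)=\cof\nabla f:\nabla g=\{f^1,g^2\}+\{g^1,f^2\}=\dv f\dv g-\tr(\nabla f\nabla g).
\]
Thus $J$ is symmetric and $J(f,f)=2\det\nabla f$. We put $\|g\|_{-1}=\sup\{\langle g,\phi\rangle:\phi\in C_c^\infty,\ \|\nabla\phi\|\le1\}$. Finally,
\[
\|z\|_\rho^2=\|\nabla z\|^2+\|\sqrt\rho\,z\|^2,\qquad V_\rho=\{z\in H^1_\loc:\ \dv z=0,\ \|z\|_\rho<\infty\}.
\]
From now on we replace $u_0$ by $\Pi u_0$. Except in Section \ref{s:B}, $\Omega=\R^2$.

\subsection{Outline of the paper}
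Section \ref{s:ex} constructs a solution satisfying \eqref{reg} and \eqref{lip}. Section \ref{s:reg} establishes the regularity of an arbitrary weak solution. Section \ref{s:un} proves that the two coincide, which completes the proof of Theorem \ref{A}. Theorems \ref{B} and \ref{C} are proved in Sections \ref{s:B} and \ref{s:C}. Appendix \ref{app} collects the standard tools and proves the density result.

\section{Proof of the existence result}\label{s:ex}

\subsection{A linear estimate}

\begin{lem}[gradient estimate]\label{lin}
Let $b\in L^\infty(0,T;H^1\cap W^{1,\infty})$ be divergence-free. Let $\varrho$ be measurable with $0<\inf\varrho\le\varrho\le2$, and let $f\in L^2L^2$ and $\phi_0\in\Ds$. The system
\[
\varrho D_b\phi-\Delta\phi+\nabla Q=\sqrt\varrho\,f,\qquad\dv\phi=0,\qquad\phi(0)=\phi_0,
\]
has a unique solution $\phi\in H^1(0,T;L^2)\cap L^2(0,T;H^2)$. With a universal constant $C$,
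\begin{equation}\label{lin1}
\frac d{dt}\|\nabla\phi\|^2+\frac1C\|(\sqrt\varrho D_b\phi,\nabla^2\phi,\nabla Q)\|^2\le C\|\nabla b\|^2\|\nabla\phi\|^2+C\|f\|^2.
\end{equation}
If $f=0$ and $D_b\varrho=0$, then $\frac d{dt}\|\sqrt\varrho\,\phi\|^2+2\|\nabla\phi\|^2=0$ and
\begin{equation}\label{lin2}
\sup_{t<T}t\|\nabla\phi\|^2+\int_0^Tt\|(\sqrt\varrho D_b\phi,\nabla^2\phi,\nabla Q)\|^2dt\le Ce^{C\|\nabla b\|^2_{L^2L^2}}\int_0^T\|\nabla\phi\|^2dt.
\end{equation}
\end{lem}

\begin{proof}
Since $b$ is bounded and $\inf\varrho>0$, Galerkin's method with the multiplier $\partial_t\phi$ gives a unique solution with $\partial_t\phi\in L^2L^2$ and $\phi\in L^\infty H^1$. The Stokes estimate gives
\[
\|(\nabla^2\phi,\nabla Q)\|\le C\|(\sqrt\varrho D_b\phi,f)\|.
\]
As in \cite{LSZ}, multiply the equation by $D_b\phi$:
\[
\frac12\frac d{dt}\|\nabla\phi\|^2+\|\sqrt\varrho D_b\phi\|^2=\int\sqrt\varrho f\cdot D_b\phi-\int(\nabla\phi\nabla b):\nabla\phi-\int\nabla Q\cdot(b\cdot\nabla\phi).
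\]
We have $\dv(b\cdot\nabla\phi)=-J(b,\phi)$. By \eqref{GN} and \eqref{W}, the last two terms are at most $C\|\nabla b\|\|\nabla\phi\|\|(\nabla^2\phi,\nabla Q)\|$. This proves \eqref{lin1}. The energy identity follows on multiplying by $\phi$. For \eqref{lin2}, multiply \eqref{lin1} by $t$ and apply Gronwall's lemma.
\end{proof}

\subsection{Uniform estimates}
Choose $u_0^n\in\Ds$ converging to $u_0$ in $L^2(\rho_0dx)$. Then choose $\rho^n_0=(\rho_0\mathbf 1_{B_{R_n}})*\eta_{\eps_n}+\delta_n$, with $0<\delta_n\le1$, so that $\rho_0^n\to\rho_0$ in $L^1_\loc$ and $\int|\rho_0^n-\rho_0||u_0^n|^2\to0$. Thus $\sqrt{\rho_0^n}u_0^n\to\sqrt{\rho_0}u_0$ in $L^2$. If $K_n$ is the function $K$ associated with these data, then $\limsup K_n(\tau)\le K(\tau)$. By \cite{D04}, system \eqref{INS} has a global smooth solution $(\rho^n,u^n)$ with these data, and $u^n\in C([0,\infty);H^m)$ for all $m$.

\begin{prop}[time-weighted estimates]
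The solutions $(\rho^n,u^n)$ satisfy \eqref{reg} and \eqref{lip} with $K_n$ in place of $K$, and with $C$ depending only on $E_0$ for large $n$.
\end{prop}

\begin{proof}
We drop the index $n$. The velocity solves the system of Lemma \ref{lin} with $\varrho=\rho$, $b=u$ and $f=0$, and $\|\nabla u\|_{L^2L^2}$ is bounded by the energy. Given $\phi\in\Ds$, split $u$, as in \cite{Zh}, into the solutions of this linear system with data $u_0-\phi$ and $\phi$. Apply the energy identity to the first and \eqref{lin1} to the second. This gives
\[
\int_0^T\|\nabla u\|^2dt\le CK(\sqrt T)^2.
\]
By \eqref{lin2}, the terms of \eqref{reg} with weight $t$ obey the same bound.

For the terms with weight $t^2$ we recall the computation of \cite[Lemma 3.2]{H1}. With $S=\nabla u-PI$ we have $\rho\dot u=\dv S$, hence $\rho D_u\dot u=\dv(D_uS-S\nabla u^T)$. Multiply by $\dot u$ and use
\[
D_u\nabla u=\nabla\dot u-(\nabla u)^2,\qquad\dv\dot u=-J(u,u),\qquad D_uJ(u,u)=2J(u,\dot u).
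\]
For $F=\frac12\|\sqrt\rho\,\dot u\|^2+\int PJ(u,u)$ we obtain
\begin{equation}\label{F}
F'+\|\nabla\dot u\|^2=\int\big((\nabla u)^2+\nabla u\nabla u^T\big):\nabla\dot u+3\int PJ(u,\dot u).
\end{equation}
By \eqref{GN}, \eqref{W} and the Stokes estimate,
\[
F'+\tfrac12\|\nabla\dot u\|^2\le C\|\nabla u\|^2\|\sqrt\rho\,\dot u\|^2,\qquad
\big|F-\tfrac12\|\sqrt\rho\,\dot u\|^2\big|\le\tfrac14\|\sqrt\rho\,\dot u\|^2+C\|\nabla u\|^4.
\]
Since $t\|\nabla u\|^2\le C$, it follows that
\[
(t^2F)'+\tfrac12t^2\|\nabla\dot u\|^2\le C\big(t\|\sqrt\rho\,\dot u\|^2+\|\nabla u\|^2\big).
\]
Integration gives \eqref{reg}. Finally, \eqref{lip} follows from \eqref{reg} and the inequality
\[
\|\nabla u\|_\infty\le C\|\nabla u\|^{1/2}\|\nabla\dot u\|^{1/2}+C\|\sqrt\rho\,\dot u\|,
\]
which holds for smooth solutions with $C$ depending only on $\sup\rho$; see \cite[Lemma 3.5]{H1} and \cite[proof of Lemma 2.3]{H2}.
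\end{proof}

\subsection{Passage to the limit}
By Lemma \ref{mass}, $u^n$ is bounded in $L^2(0,T;H^1_\loc)$. On compact subintervals of $(0,\infty)$, $u^n$ is bounded in $L^\infty H^2_\loc$ and $\dot u^n$ in $L^2H^1_\loc$, so $\partial_tu^n$ is locally bounded in $L^2$. Hence a subsequence converges to some $u$ in $L^2_\loc((0,\infty)\times\R^2)$ and in $L^1_\loc([0,\infty)\times\R^2)$. By (T2) in Appendix \ref{app}, $\rho^n$ converges in $L^1_\loc$ to the solution $\rho$ of the continuity equation.

The term $\rho^nu^n\otimes u^n$ is bounded in $L^\infty L^1$, so its contribution to \eqref{weak} from times $t<\tau$ is $O(\tau)$, uniformly in $n$. We can therefore pass to the limit in \eqref{weak}. The limit is a global weak solution, and it satisfies \eqref{reg} and \eqref{lip} by lower semicontinuity. For $t>0$ it also satisfies
\begin{equation}\label{strong}
D_uu=\dot u\in L^2_\loc H^1_\loc,\qquad\rho\dot u=\Delta u-\nabla P,\qquad\dv\dot u=-2\det\nabla u.
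\end{equation}

\section{Regularity of weak solutions}\label{s:reg}

\begin{prop}[every weak solution is strong for $t>0$]\label{p:reg}
Let $(\rho,v)$ be a weak solution on $(0,T)$. There is a field $\dot v$, defined on $\{\rho>0\}$, such that $D_v(\sqrt\rho\,v)=\sqrt\rho\,\dot v$ and
\begin{equation}\label{r1}
\sup_{t<T}t\|\nabla v\|^2+\int_0^Tt\|(\sqrt\rho\,\dot v,\nabla^2v)\|^2dt<\infty.
\end{equation}
For almost every $t$,
\begin{equation}\label{r2}
\int\rho\dot v\cdot\phi=-\int\nabla v:\nabla\phi\qquad\text{for all }\phi\in V_{\rho(t)}.
\end{equation}
The functions $\sqrt\rho\,v$ and $(\sqrt\rho\,v)\circ X_v$ belong to $C([0,T];L^2)$ and equal $\sqrt{\rho_0}u_0$ at $t=0$. The energy equality \eqref{energy} holds.
\end{prop}

\begin{proof}
By (T1), $0\le\rho\le1$. Let $\mathcal V$ be the space of divergence-free fields $w$ with
\[
\|w\|^2_{\mathcal V}=\int_0^T\|w(t)\|^2_{\rho(t)}dt<\infty.
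\]
By Lemma \ref{mass} it is a Hilbert space, continuously embedded in $L^2H^1_\loc$. The divergence-free fields of $C_c^\infty((0,T)\times\R^2)$ are dense in $\mathcal V$. Indeed, if $w$ is orthogonal to them, then for almost every $t$ the field $w(t)$ is orthogonal in $V_{\rho(t)}$ to a countable $H^1$-dense subset of $\Ds$, so $w(t)=0$ by Proposition \ref{dens}. Fix such test fields $b^n$ converging to $v$ in $\mathcal V$.

\head{Step 1: a regular solution of the linear problem.}
Let $\rho^n$ be transported by $b^n$ from $\rho_0$. By (T2), $\rho^n\to\rho$. Choose $u_0^n\in\Ds$ converging to $u_0$ in $L^2(\rho_0dx)$, and $\delta_n\downarrow0$ with $\delta_n\|u_0^n\|^2\to0$. Let $v^n$ be given by Lemma \ref{lin} with $\varrho=\varrho^n:=\rho^n+\delta_n$, $b=b^n$, $f=0$ and data $u_0^n$.

The energy identity and \eqref{lin2} give bounds that are uniform in $n$. The mass of $\rho^n(t)$ in a fixed large disc is bounded below uniformly for large $n$, by (T2) and Lemma \ref{mass}. So $v^n$ is bounded in $L^2H^1_\loc$. Along a subsequence, $v^n\rightharpoonup\bar v$ in that space, and $\sqrt{t\varrho^n}D_{b^n}v^n\rightharpoonup\sqrt t\,g$ in $L^2L^2$. The coefficients $\varrho^n$ and $b^n$ converge strongly. Hence $\bar v\in\mathcal V$ satisfies the bounds on $\nabla\bar v$ and $\nabla^2\bar v$ in \eqref{r1}, and
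\begin{equation}\label{r3}
\|\sqrt\rho\,\bar v\|_{L^\infty L^2}\le\|\sqrt{\rho_0}u_0\|,\qquad D_v(\rho\bar v)=\sqrt\rho\,g,\qquad\int\sqrt\rho\,g\cdot\phi=-\int\nabla\bar v:\nabla\phi\quad(\phi\in\Ds).
\end{equation}
Moreover $\iint\rho\bar v\cdot D_v\phi-\nabla\bar v:\nabla\phi=-\int\rho_0u_0\cdot\phi(0)$ for the test fields of Definition \ref{def}.

\head{Step 2: duality argument.}
We show that $w=v-\bar v$ vanishes. For the same test fields,
\begin{equation}\label{r4}
\iint\rho w\cdot D_v\phi-\nabla w:\nabla\phi=0.
\end{equation}
Since $\rho w\in L^2L^2$ and $\rho w\otimes v\in L^2L^1$, this extends to divergence-free $\phi\in H^1(0,T;H^3)$ with $\phi(T)=0$. Fix $\delta\in(0,1)$. By Lemma \ref{lin}, with time reversed, we can solve
\begin{equation}\label{r5}
(\rho+\delta)D_{b^n}\phi^n+\Delta\phi^n-\nabla Q^n=\rho w,\qquad\dv\phi^n=0,\qquad\phi^n(T)=0.
\end{equation}
Put $g^n=D_{b^n}\phi^n$. Estimate \eqref{lin1} does not require the density to be transported by $b^n$, so
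\[
\|\nabla\phi^n\|_{L^\infty L^2}+\|(\sqrt{\rho+\delta}\,g^n,\nabla^2\phi^n)\|_{L^2L^2}\le C,
\]
with $C$ independent of $n$ and $\delta$. Let $(g_\delta,M_\delta)$ be a weak limit of $(g^n,\nabla\phi^n)$ in $L^2L^2$.

Take $\phi=\phi^n*\eta_\eps$ in \eqref{r4}. We have
\[
D_v\phi=g^n*\eta_\eps+(v-b^n)\cdot(\nabla\phi^n*\eta_\eps)+\int\eta_\eps(h)\big(b^n-b^n(\cdot-h)\big)\cdot\nabla\phi^n(\cdot-h)\,dh.
\]
The second term, multiplied by $\sqrt\rho$, is $O(\eps^{-1}\|v-b^n\|_{\mathcal V})$ in $L^2L^2$. The third is $O(\eps^{1/2})$ in $L^1L^2$, because $\|b^n-b^n(\cdot-h)\|_4\le C|h|^{1/2}\|\nabla b^n\|$. Letting $n\to\infty$ and then $\eps\to0$ gives
\[
\iint\rho w\cdot g_\delta-\nabla w:M_\delta=0.
\]
Now let $(G,M)$ be a weak limit of $(\sqrt\rho\,g_\delta,M_\delta)$ as $\delta\to0$, and note that $\delta g_\delta\to0$ in $L^2L^2$. The last identity and \eqref{r5} yield
\[
\iint\sqrt\rho\,w\cdot G-\nabla w:M=0,\qquad\iint\sqrt\rho\,\phi\cdot G-\nabla\phi:M=\iint\rho w\cdot\phi
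\]
for all divergence-free test fields $\phi$. Letting $\phi\to w$ in $\mathcal V$, we find $\sqrt\rho\,w=0$. Then \eqref{r4} reduces to $\iint\nabla w:\nabla\phi=0$, and letting $\phi\to w$ again gives $\nabla w=0$. Thus $w=0$.

\head{Step 3: continuity in time.}
Define $\dot v$ by $\sqrt\rho\,\dot v=g\mathbf 1_{\{\rho>0\}}$. Then \eqref{r1} holds, and \eqref{r2} follows from \eqref{r3} and Proposition \ref{dens}. By (T3), the function $h(t)=(\sqrt\rho\,v)\circ X_v=\sqrt{\rho_0}\,v\circ X_v$ is locally absolutely continuous from $(0,T]$ to $L^2$, with derivative $(\sqrt\rho\,\dot v)\circ X_v$.

For $\phi\in\Ds$ we have $\phi\circ X_v(t)\to\phi$ in $L^2$ as $t\to0$. So \eqref{weak} gives $\int h(t)\cdot\sqrt{\rho_0}\phi\to\int\rho_0u_0\cdot\phi$. Since $u_0=\Pi u_0$, this extends to $\phi=u_0$. Together with $\|h(t)\|\le\|\sqrt{\rho_0}u_0\|$, it shows that $h(t)\to\sqrt{\rho_0}u_0$ strongly.

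Composition with $X_v(t)$ is a strongly continuous family of unitary operators on $L^2$, so $\sqrt\rho\,v$ is continuous too. Taking $\phi=v$ in \eqref{r2} gives $\frac d{dt}\|h\|^2=-2\|\nabla v\|^2$, which is the energy equality.
\end{proof}

\section{Proof of the uniqueness result}\label{s:un}

Let $(\rho_u,u)$ be the solution of Section \ref{s:ex}, and let $(\rho,v)$ be any weak solution with the same data. Proposition \ref{p:reg} applies to both. Define
\[
k(t)^2=\|(\nabla u,\nabla v)\|^2+t\|(\nabla^2u,\nabla^2v,\nabla P)\|^2+t^2\|\nabla\dot u\|^2.
\]
Then $k\in L^2(0,T)$, and \eqref{GN} gives
\begin{equation}\label{Lp}
\|(\nabla u,\nabla v)\|_p\le C\sqrt p\;t^{\frac1p-\frac12}k(t)\qquad(2\le p<\infty).
\end{equation}
In particular the gradients are in $L^1L^4$. By Morrey's inequality, $|u|+|v|\le c(t)(1+|x|)$ with $c\in L^1(0,T)$. So both flows and their inverses are locally bounded, uniformly in time.

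\subsection{The relative flow}
Set
\[
\Psi(t)=X_u(t)\circ X_v(t)^{-1},\qquad\zeta=\Psi-\mathrm{id}.
\]
The map $\Psi(t)$ preserves Lebesgue measure, and $\rho_u\circ\Psi=\rho$.

\begin{lem}[Sobolev regularity of the relative flow]\label{flow}
Let $q\in[2,\infty)$. If $\|k\|_{L^2(0,T)}$ is small enough, depending on $q$, then $\|\nabla\zeta(t)\|_q\le t^{1/q}\kappa_q(t)$. Here $\kappa_q$ is bounded, tends to $0$ as $t\to0$, and belongs to $L^2((0,T),dt/t)$. If $q>2$, then also $\det\nabla\Psi=1$.
\end{lem}

\begin{proof}
First replace $u$ and $v$ by their mollifications in space. These satisfy \eqref{Lp} and have smooth flows. The matrix $M=\nabla\Psi\circ X_v=\nabla X_u(\nabla X_v)^{-1}$ solves
\[
\partial_tM=(\nabla u\circ X_u)M-M(\nabla v\circ X_v),\qquad M(0)=I.
\]
Therefore
\begin{equation}\label{H}
|M-I|\le e^H-1,\qquad H(t)=\int_0^t|\nabla u|\circ X_u+|\nabla v|\circ X_v\,ds.
\end{equation}
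The flows preserve measure. So \eqref{Lp} gives $\|H(t)\|_p\le C\sqrt p\,t^{1/p}\mu_p(t)$, where
\[
\mu_p(t)=t^{-1/p}\int_0^ts^{\frac1p-\frac12}k(s)\,ds.
\]
By the inequalities of Cauchy--Schwarz and Hardy,
\[
\mu_p(t)\le\sqrt p\,\|k\|_{L^2(0,t)},\qquad\|\mu_p\|_{L^2(dt/t)}\le p\|k\|_{L^2(0,T)}.
\]
Expanding the exponential, we get
\[
\|e^H-1\|_q\le\sum_{m\ge1}\frac{\|H\|_{qm}^m}{m!}\le t^{1/q}\kappa_q,\qquad\kappa_q:=\sum_{m\ge1}\frac{(C\sqrt{qm}\,\mu_{qm})^m}{m!}.
\]
The $m$-th term of $\kappa_q(t)$ is at most $(Ceq\|k\|_{L^2(0,t)})^m$. Its norm in $L^2(dt/t)$ is at most $\sqrt{qm}\,(Ceq\|k\|_{L^2(0,T)})^m$. So $\kappa_q$ has the stated properties if $Ceq\|k\|_{L^2(0,T)}\le\frac12$.

Now remove the mollification. The flows converge locally in measure by (T2) and are locally bounded. Since $\int\Psi\phi=\int X_u\,\phi(X_v)$, the relative flows converge in the sense of distributions. The bound on $\nabla\zeta$ passes to the limit. For $q>2$ so does the identity $\det\nabla\Psi=1$, by weak continuity of the determinant.
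\end{proof}

We shorten $T$ so that the lemma applies with $q=2$ and $q=4$, and put $\kappa=\kappa_2+\kappa_4$. Since $\Psi\in W^{1,4}_\loc$ preserves measure, the chain rule holds for $f\circ\Psi$ with $f\in H^1_\loc$, by approximation of $f$. Likewise, for vector fields $f$ and matrix fields $S$ in $H^1_\loc$,
\begin{equation}\label{piola}
\dv(f\circ\Psi)=(\dv f)\circ\Psi-J(\zeta,f\circ\Psi),\qquad(\dv S)\circ\Psi=\dv\big((S\circ\Psi)(I+\cof\nabla\zeta)\big).
\end{equation}
Here we used $\cof\nabla\Psi=I+\cof\nabla\zeta$, which is specific to two dimensions.

Let $p\ge4$ be a parameter, to be sent to infinity, and set
\[
\lambda(t)=t^{-1/2}\|\nabla\zeta(t)\|\le\kappa(t),\qquad\Lambda=\lambda+e^{-p}\kappa.
\]
In the rest of this section, constants may depend on the two solutions, but not on $p$ or $t$.

\begin{lem}[product estimates]\label{prod}
With $U=(\nabla u)\circ\Psi$,
\begin{equation}\label{p1}
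\big\|(|U|+|\nabla v|)\,|\nabla\zeta|\big\|\le C\sqrt p\,k\Lambda.
\end{equation}
For every $f\in H^1_\loc$ with $\nabla f\in L^2$, and $i=1,2$,
\begin{equation}\label{p2}
\|\{f\circ\Psi,\zeta^i\}\|_{-1}\le C\sqrt{pt}\,\|\nabla f\|\Lambda.
\end{equation}
\end{lem}

\begin{proof}
By H\"older's inequality, any function $F$ satisfies
\begin{equation}\label{p0}
\|F\nabla\zeta\|\le\|F\|_p\|\nabla\zeta\|^{1-\frac4p}\|\nabla\zeta\|_4^{\frac4p}\le\|F\|_p\,t^{\frac12-\frac1p}\lambda^{1-\frac4p}\kappa^{\frac4p}\le e^4\|F\|_p\,t^{\frac12-\frac1p}\Lambda.
\end{equation}
With \eqref{Lp}, this gives \eqref{p1}.

For \eqref{p2}, write $f=f^\flat+f^\sharp$ with $f^\flat=f*\eta_{\sqrt t}$. Then
\[
\|\nabla(f^\flat\circ\Psi)\|\le\|\nabla f^\flat\|+\|\nabla f^\flat\|_\infty\|\nabla\zeta\|\le C\|\nabla f\|.
\]
So \eqref{W} bounds the contribution of $f^\flat$ by $C\|\nabla f\|\sqrt t\,\lambda$. Writing the Jacobian as a divergence, the contribution of $f^\sharp$ is at most $\|(f^\sharp\circ\Psi)\nabla\zeta\|$. We have $\|f^\sharp\|\le C\sqrt t\|\nabla f\|$, hence $\|f^\sharp\|_p\le C\sqrt p\,t^{1/p}\|\nabla f\|$ by \eqref{GN}. We conclude with \eqref{p0}.
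\end{proof}

\subsection{The corrector}
From now on $D=D_v$. Set
\[
\bar u=u\circ\Psi,\qquad w=\bar u-v.
\]
Since $\bar u\circ X_v=u\circ X_u$ and $\zeta\circ X_v=X_u-X_v$, property (T3) gives $D\bar u=\dot u\circ\Psi$ and $D\zeta=w$. Consequently
\begin{equation}\label{kin}
\nabla\bar u=U+U\nabla\zeta,\qquad D\nabla\zeta=\nabla w-\nabla\zeta\nabla v.
\end{equation}
We have $\|\nabla\bar u\|\le\|\nabla u\|+\|\nabla u\|_4\|\nabla\zeta\|_4$. By \eqref{Lp} and \eqref{reg}, it follows that
\begin{equation}\label{ubar}
\|\nabla\bar u\|\le C\min(k,t^{-1/2}).
\end{equation}

\begin{lem}[estimates for the corrector]\label{corr}
There is a field $z$, with $z(t)\in H^1$ and $\dv z=\dv\bar u$, such that
\begin{equation}\label{z}
\|z\|\le C\lambda,\qquad\|\nabla z\|\le C\sqrt p\,k\Lambda,\qquad\|Dz\|\le Ck\big(\|\nabla w\|+\sqrt p\,k\Lambda+\sqrt{p/t}\,\Lambda\big).
\end{equation}
\end{lem}

\begin{proof}
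By \eqref{piola} and \eqref{kin},
\[
\dv\bar u=-J(\zeta,\bar u)=\tr(U\nabla\zeta).
\]
The first expression, with \eqref{W} and \eqref{ubar}, gives $\|\dv\bar u\|_{-1}\le C\lambda$. The second, with \eqref{p1}, gives $\|\dv\bar u\|\le C\sqrt p\,k\Lambda$. Let $z=\nabla\Delta^{-1}\dv\bar u$ be the curl-free field in $L^2$ with this divergence. It satisfies the first two bounds.

We now compute the curl and the divergence of $Dz$. Since $z$ is curl-free, $v\cdot\nabla z=\nabla(v\cdot z)-\sum_jz^j\nabla v^j$. Thus
\begin{equation}\label{curl}
\curl Dz=\sum_j\{v^j,z^j\}.
\end{equation}
Since $\bar u-z$ is divergence-free, $\dv D(\bar u-z)=-J(v,\bar u-z)$. On the other hand, \eqref{strong}, \eqref{piola} and $\det\nabla\bar u=\det U$ give
\[
\dv D\bar u=\dv(\dot u\circ\Psi)=-J(\bar u,\bar u)-J(\zeta,\dot u\circ\Psi).
\]
Subtracting, we arrive at
\begin{equation}\label{div}
\dv Dz=-J(\bar u,w)-J(v,z)-J(\zeta,\dot u\circ\Psi).
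\end{equation}
By \eqref{W} and \eqref{p2}, the $\|\cdot\|_{-1}$ norms of \eqref{curl} and \eqref{div} are at most
\[
C\big(\|\nabla\bar u\|\|\nabla w\|+\|\nabla v\|\|\nabla z\|+\sqrt{pt}\,\|\nabla\dot u\|\Lambda\big).
\]
This is bounded by the right-hand side of the third estimate in \eqref{z}, because $t\|\nabla\dot u\|\le k$. Hence there is a field $Z\in L^1_\loc((0,T];L^2)$ that satisfies this estimate and has the same divergence and curl as $Dz$.

It remains to check that $Dz=Z$. For $\chi\in C_c^\infty(0,T)$, the field $\int\chi(Dz-Z)\,dt$ is harmonic. By the growth bound on $v$, it has the form $h_1+\dv h_2$ with $h_1\in L^2$ and $h_2/(1+|x|)\in L^2$. Its averages against $\eta_R(x_0-\cdot)$ therefore tend to $0$ as $R\to\infty$. By the mean value property it vanishes.
\end{proof}

\subsection{The relative energy}
Put $\varphi=w-z$. Then $\varphi(t)\in V_{\rho(t)}$ for almost every $t$, and by \eqref{z},
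\begin{equation}\label{wphi}
\|\nabla w\|\le\|\nabla\varphi\|+C\sqrt p\,k\Lambda.
\end{equation}

\head{Step 1: control of the difference of the velocities.}
Compose the equation $\rho_u\dot u=\dv(\nabla u-PI)$ with $\Psi$ and use \eqref{piola}. For $\phi\in\Ds$ we get
\[
\int\rho\,(\dot u\circ\Psi)\cdot\phi=-\int U:\nabla\phi-\int(U\cof\nabla\zeta):\nabla\phi+\int(P\circ\Psi)J(\zeta,\phi).
\]
After an integration by parts, \eqref{p2} bounds the last term by $C\sqrt p\,k\Lambda\|\nabla\phi\|$. Subtract \eqref{r2} and write $U-\nabla v=\nabla\varphi+\nabla z-U\nabla\zeta$. By \eqref{p1} and \eqref{z},
\[
\Big|\int\rho\,(\dot u\circ\Psi-\dot v)\cdot\phi+\int\nabla\varphi:\nabla\phi\Big|\le C\sqrt p\,k\Lambda\|\nabla\phi\|.
\]
Proposition \ref{dens} allows us to take $\phi=\varphi$.

By (T3), $(\sqrt\rho\,\varphi)\circ X_v$ is locally absolutely continuous from $(0,T]$ to $L^2$. Its derivative is $\big(\sqrt\rho\,(\dot u\circ\Psi-\dot v-Dz)\big)\circ X_v$. Using \eqref{z} and \eqref{wphi}, we obtain
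\begin{multline*}
\frac12\frac d{dt}\|\sqrt\rho\,\varphi\|^2+\|\nabla\varphi\|^2\\
\le C\sqrt p\,k\Lambda\|\nabla\varphi\|+Ck\|\sqrt\rho\,\varphi\|\big(\|\nabla\varphi\|+\sqrt p\,k\Lambda+\sqrt{p/t}\,\Lambda\big).
\end{multline*}
Young's inequality then gives
\begin{equation}\label{e1}
\frac d{dt}\|\sqrt\rho\,\varphi\|^2+\|\nabla\varphi\|^2\le Cpk^2\big(\|\sqrt\rho\,\varphi\|^2+\Lambda^2\big)+\frac{\Lambda^2}{16t}.
\end{equation}

\head{Step 2: control of the relative flow.}
By \eqref{kin}, (T3), \eqref{p1} and \eqref{wphi},
\[
\frac d{dt}\|\nabla\zeta\|^2\le2\|\nabla\zeta\|\big(\|\nabla\varphi\|+C\sqrt p\,k\Lambda\big).
\]
Since $\|\nabla\zeta\|^2=t\lambda^2$, Young's inequality yields
\begin{equation}\label{e2}
\frac d{dt}\lambda^2+\frac{\lambda^2}{2t}\le4\|\nabla\varphi\|^2+Cpk^2\Lambda^2.
\end{equation}

\head{Step 3: conclusion.}
Let $\mathcal E=\|\sqrt\rho\,\varphi\|^2+\frac14\lambda^2$, which does not depend on $p$. Add \eqref{e1} to one quarter of \eqref{e2}, and use $\Lambda^2\le2\lambda^2+2e^{-2p}\kappa^2$. The terms in $\lambda^2/t$ cancel, and we are left with
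\[
\mathcal E'\le C_1pk^2\mathcal E+Ce^{-2p}\big(pk^2+\kappa^2/t\big).
\]
As $t\to0$, $\lambda$ and $\|z\|$ tend to $0$. So does $\|\sqrt\rho\,w\|=\|\sqrt{\rho_0}(u\circ X_u-v\circ X_v)\|$, by Proposition \ref{p:reg}. Thus $\mathcal E(0+)=0$. Since $k^2$ and $\kappa^2/t$ are integrable, Gronwall's lemma gives
\[
\mathcal E(t)\le Cp\exp\Big(-2p+C_1p\int_0^tk^2ds\Big).
\]
Choose $T_1>0$ with $C_1\int_0^{T_1}k^2\le1$ and let $p\to\infty$. We obtain $\mathcal E=0$ on $(0,T_1)$.

Hence $\nabla\zeta=0$, $z=0$ and $\sqrt\rho\,w=0$ on this interval. By \eqref{kin}, $\nabla w=0$. Since $\rho(t)\not\equiv0$, it follows that $w=0$. Then $D\zeta=0$, so $\Psi=\mathrm{id}$ and $(\rho,v)=(\rho_u,u)$ on $(0,T_1)$.

Finally, suppose that the two solutions agree up to a time $T^*$ smaller than the original $T$. By continuity they have the same density and the same momentum at $T^*$. Their translates by $T^*$ satisfy all the bounds used in this section, so they agree on a longer interval. This proves uniqueness on the whole interval. Together with Section \ref{s:ex} and Proposition \ref{p:reg}, it proves Theorem \ref{A}.\qed

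\section{Proof of Theorem \ref{B}}\label{s:B}

In both cases $V_\rho$ is replaced by the usual space of divergence-free fields in $H^1(\T^2)$ or $H^1_0(\Omega)$, in which $\Ds$ is dense. So Proposition \ref{dens} is not needed. In Step 2 of Section \ref{s:reg} we omit the mollification, because $\phi^n$ is itself admissible in \eqref{r4}. The only error term is then bounded by
\[
\|\sqrt\rho\,w\|_{L^\infty L^2}\|v-b^n\|_{L^2L^4}\|\nabla\phi^n\|_{L^2L^4},
\]
which tends to $0$. The estimate \eqref{lip} was not used in Sections \ref{s:reg} and \ref{s:un}. The other changes are as follows.

\subsection{The torus}
Inequality \eqref{W} holds on $\T^2$. So does \eqref{GN} for functions of mean zero, which are the only ones to which it is applied. Smooth approximate solutions are again provided by \cite{D04}. We lift the flows to $\R^2$, so that $\zeta$ is periodic. In Lemma \ref{corr} we take $z$ of mean zero. Then $Dz$ has mean zero and is determined by its divergence and curl. The rest of the proof is unchanged.

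\subsection{Bounded domains}
We extend velocities by zero. We extend pressures by a Sobolev extension operator, so that $\|\nabla P\|_{L^2(\R^2)}\le C\|\nabla P\|_{L^2(\Omega)}$. Norms of second derivatives are taken in $\Omega$. Then \eqref{W} applies to the extended functions. Inequality \eqref{GN} holds for gradients of fields in $H^2\cap H^1_0$, with a constant depending on $\Omega$, and so \eqref{Lp} holds.

Lemma \ref{lin} is proved with the Dirichlet Stokes estimate. No boundary terms appear, because $b=0$ on $\partial\Omega$. The approximate solutions are the global strong solutions of \cite{LS}, with $\rho\in C^1$ and $\partial_tu,\nabla^2u\in L^q_{t,x}$ for a large $q$. Differentiating the equation in time shows that, locally in $t>0$,
\[
\partial_tu\in H^1L^2\cap L^2H^2,\qquad\nabla\partial_tP\in L^2L^2,\qquad u\in L^2H^3.
\]
This justifies \eqref{F}, with no boundary terms because $\dot u=0$ on $\partial\Omega$; compare \cite[Section 3]{Wa}. Thus \eqref{reg}, \eqref{strong} and Proposition \ref{p:reg} hold, and $\dot u(t)\in H^1_0(\Omega)$.

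The flows preserve $\Omega$ and are the identity outside. Lemmas \ref{flow}, \ref{prod} and \ref{corr} apply in $\R^2$ to the extended fields. They give a corrector, which we now call $z_0$, that satisfies \eqref{z} but need not vanish on $\partial\Omega$. We modify it as follows.

Outside $\overline\Omega$, the field $z_0$ is divergence-free and curl-free, hence harmonic. Its flux through each component of $\partial\Omega$ vanishes, since $\bar u-z_0$ is divergence-free in $\R^2$ and $\bar u\in H^1_0(\Omega)$. Let $(s,d)$ be normal coordinates near $\partial\Omega$, with $d>0$ inside. In a collar $\{-4d_0<d<0\}$ we can write $z_0=\nabla^\perp\psi$, where $\psi$ has mean zero on each component. Take a cutoff $\chi$, equal to $1$ near $0$ and to $0$ for $d\ge d_0$, and define in $\Omega$
\[
z_1=\nabla^\perp\Big(\chi(d)\big(3\psi(s,-d)-2\psi(s,-2d)\big)\Big).
\]
Then $z_1$ is divergence-free and has the same trace as $z_0$. It is given by a linear operator that does not depend on time, and
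\[
\|z_1\|\le C\|z_0\|_{L^2(\R^2\setminus\Omega)},\qquad\|\nabla z_1\|+\|d\,\nabla z_1\|_\infty\le C\|z_0\|_{H^1}\le C\|\nabla z_0\|.
\]
The $L^\infty$ bound comes from interior estimates for the harmonic function $\psi$. The last inequality holds because $\dv\bar u$ has mean zero and is supported in $\overline\Omega$.

Outside $\Omega$ we have $\partial_tz_0=Dz_0$, so $\|\partial_tz_1\|\le C\|Dz_0\|$. By Hardy's inequality,
\[
\|v\cdot\nabla z_1\|\le\|v/d\|\,\|d\,\nabla z_1\|_\infty\le Ck\|\nabla z_0\|.
\]
Therefore $z=z_0-z_1$ belongs to $H^1_0(\Omega)$, has the same divergence as $\bar u$, and satisfies \eqref{z}. Now $\varphi=w-z$ is a divergence-free field in $H^1_0(\Omega)$, and the three steps of the relative energy argument apply without change.\qed

\section{Proof of Theorem \ref{C}}\label{s:C}

\head{Proof of (i).}
Let $X^n$ be the flow of $u*\eta_{1/n}$, and let $H^n$ be defined by \eqref{H} with $v=0$. All bounds below are uniform in $n$. The proof of Lemma \ref{flow} bounds $e^{H^n(\tau)}-1$ in $L^q$ for $\tau\le T_q$, where $T_q>0$ is small. For $t>\tau$, the difference $H^n(t)-H^n(\tau)$ is bounded in $L^2$, and \eqref{lip} gives
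\begin{equation}\label{log}
0\le H^n(t)-H^n(\tau)\le C\sqrt{\log(t/\tau)}.
\end{equation}
Hence $\nabla X^n_t-I$ is bounded in $L^q$ for every $q\in[2,\infty)$. The same holds for the inverse map, since $\det\nabla X_t^n=1$. By Morrey's inequality, $X^n_t$ and its inverse converge locally uniformly. This proves the first assertion.

Let $\omega$ be arclength measure on $\partial D$, so that $\omega(B(x,r))\le Cr$. Let $\omega_s$ be its image under $X^n_s$. For $s\le\min(1,T_4)$ the inverse of $X^n_s$ is uniformly $\frac12$-H\"older at distances at most $1$. So $\omega_s(B(x,r))\le Cr^{1/2}$ for $r\le1$. The Bessel kernel of order $\frac74$ is $O(|x|^{-1/4})$, and therefore $\omega_s$ is bounded in $H^{-7/8}$. By \eqref{reg},
\[
\int|\nabla u*\eta_{1/n}|(s)\,d\omega_s\le C\|\nabla u(s)\|^{1/8}\|\nabla u(s)\|_{H^1}^{7/8}\le Cs^{-15/16}.
\]
Thus $\int H^n(\tau)\,d\omega\le C\tau^{1/16}$ for small $\tau$. By \eqref{log} and Chebyshev's inequality,
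\[
\omega\big(\big\{H^n(t)>1+C\sqrt{\log(t/\tau)}\big\}\big)\le C\tau^{1/16}.
\]
So $H^n(t)$ has Gaussian tails with respect to $\omega$, and $\int e^{H^n(t)}d\omega$ is bounded. This integral bounds the length of $X^n_t(\partial D)$. Length is lower semicontinuous under uniform convergence of curves, so $\partial X_t(D)=X_t(\partial D)$ has finite length.

\head{Proof of (ii).}
For $\tau\le1$, estimates \eqref{reg} and \eqref{lip} give
\[
\int_{\tau/2}^\tau\big(\|\nabla u\|_\infty+\|\sqrt\rho\,\dot u\|+\tau^{1/2}\|\nabla\dot u\|\big)dt\le C\tau^{s/2}.
\]
Summing over dyadic $\tau$, we find that $\nabla u\in L^1L^\infty$ and $\rho\dot u\in L^1L^2$ near $t=0$. In particular $X_t$ is bi-Lipschitz.

By Lemma \ref{mass}, $\|\dot u\|_{L^r(B_R)}\le C(\|\sqrt\rho\,\dot u\|+\|\nabla\dot u\|)$ for all finite $r$ and $R$. Let $1-2/q=\gamma<\theta<s$. Interpolating between $L^2$ and a suitable $L^r$ gives
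\[
\int_{\tau/2}^\tau\|\rho\dot u\|_{L^q(B_R)}dt\le C\tau^{(s-\theta)/2}.
\]
This is again summable over dyadic $\tau$. Local Stokes estimates yield $\nabla^2u\in L^1(0,t;L^q_\loc)$, hence $\nabla u\in L^1(0,t;C^{0,\gamma}_\loc)$. Therefore $X_t$ and its inverse are of class $C^{1,\gamma}_\loc$.\qed

\appendix
\section{Functional spaces and inequalities}\label{app}

\subsection{Classical inequalities}
For $2\le p<\infty$, the Gagliardo--Nirenberg inequality holds in the form
\begin{equation}\label{GN}
\|f\|_p\le C\sqrt p\,\|f\|^{2/p}\|\nabla f\|^{1-2/p}\qquad(f\in H^1(\R^2)),
\end{equation}
with $C$ independent of $p$. Similarly, on a square $Q$ of side $r$,
\[
\|f-f_Q\|_{L^p(Q)}\le C\sqrt p\,r^{2/p}\|\nabla f\|_{L^2(Q)},
\]
where $f_Q$ is the mean of $f$. Wente's inequality \cite{We,CLMS} states that for $f,g\in H^1_\loc(\R^2)$ with square-integrable gradients,
\begin{equation}\label{W}
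\|\{f,g\}\|_{-1}\le C\|\nabla f\|\|\nabla g\|.
\end{equation}
We also use a theorem of Bourgain and Brezis \cite[Section 7]{BB}. If $B$ is a disc and $g\in L^2(B)$ has mean zero, there is $Y\in H^1_0(B)\cap L^\infty(B)$ with
\begin{equation}\label{BB}
\dv Y=g,\qquad\|\nabla Y\|+\|Y\|_\infty\le C\|g\|.
\end{equation}
By scaling, $C$ does not depend on $B$.

\subsection{Transport}
Let $b\in L^2(0,T;H^1_\loc)$ be divergence-free with $\nabla b\in L^2L^2$. Writing $b=b*\eta_1+(b-b*\eta_1)$ shows that $b/(1+|x|)\in L^1(0,T;L^1+L^\infty)$. The theory of DiPerna and Lions \cite{DL,Am} therefore gives the following facts.
\begin{enumerate}
\item[(T1)] The field $b$ has a unique regular Lagrangian flow $X_b(t)$, which preserves measure and is invertible almost everywhere. For $\rho_0\in L^\infty$, the only bounded solution of $D_b\rho=0$ with initial value $\rho_0$ is $\rho_0\circ X_b^{-1}$. It belongs to $C([0,T];L^1_\loc)$.
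\item[(T2)] Let $b^n\to b$ in $L^1_\loc([0,T]\times\R^2)$, with $b^n$ divergence-free and in $L^1(0,T;\mathrm{Lip})$. Then the flows converge locally in measure. If $\rho_0^n\to\rho_0$ boundedly in $L^1_\loc$, the transported densities converge in $C([0,T];L^1_\loc)$.
\item[(T3)] Let $h\in L^2_\loc$ and $g\in L^1_\loc$ on $(0,T)\times\R^2$. Then $D_bh=g$ if and only if, for almost every $y$, the function $t\mapsto h(t,X_b(t,y))$ agrees almost everywhere with a locally absolutely continuous function whose derivative is $g(t,X_b(t,y))$.
\end{enumerate}
In (T3), one implication is the commutator lemma of \cite{DL}, and the other is a change of variables.

\begin{lem}[local mass, after \cite{H1}]\label{mass}
Let $(\rho,u)$ be a weak solution on $(0,T)$. There are $R_0,c>0$, depending only on $\rho_0$, $T$ and $\|\sqrt\rho\,u\|_{L^\infty L^2}$, such that $\int_{B_{R_0}}\rho(t)\ge c$ for all $t$. Consequently $\|f\|_{H^1(B_R)}\le C_R\|f\|_{\rho(t)}$ for all $R$ and $f$, uniformly in $t$.
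\end{lem}

\begin{proof}
Testing the continuity equation with $\chi^2$ gives
\[
\|\sqrt{\rho(t)}\chi\|\ge\|\sqrt{\rho_0}\chi\|-t\|\nabla\chi\|_\infty\|\sqrt\rho\,u\|_{L^\infty L^2}.
\]
Take for $\chi$ a cutoff at a large scale. The second assertion follows from Poincar\'e's inequality.
\end{proof}

\subsection{Density of test fields}

\begin{prop}[density in the energy space]\label{dens}
Let $0\le\rho\le1$ be measurable on $\R^2$ with $\rho\not\equiv0$. Then $\Ds$ is dense in $V_\rho$.
\end{prop}

\begin{proof}
Replacing $\rho$ by $\max(\rho,\mathbf 1_{B_1})$ gives an equivalent norm, by Poincar\'e's inequality. So we may assume $\int\rho>1$. Let $W$ be the Hilbert space of all fields, divergence-free or not, with $\|\cdot\|_\rho<\infty$. Let $L=\langle h,\cdot\rangle_W$ be a continuous functional that vanishes on $\Ds$, and let $v\in V_\rho$. We must show that $L(v)=0$.

\head{Step 1: a Hardy inequality.}
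We use the critical radius of the theory of Schr\"odinger operators \cite{Sh},
\[
\ell(x)=\min\Big\{r>0:\int_{B(x,r)}\rho\ge1\Big\}.
\]
It is $1$-Lipschitz and larger than $\frac12$. Tile the plane by squares of side $r\ge\frac12$. If a square $Q$ meets $\{\ell\le r\}$, there is a function $0\le m\le\rho\mathbf 1_{3Q}$ with $\int m=1$. All $L^q$ norms of $m$ are at most $1$, so
\[
|v_{3Q}|\le\Big|\int mv\Big|+\|v-v_{3Q}\|_{L^p(3Q)}\le\|\sqrt\rho\,v\|_{L^2(3Q)}+C\sqrt p\,r^{2/p}\|\nabla v\|_{L^2(3Q)}.
\]
Take $p=2+\log(2+r)$, apply Poincar\'e's inequality and sum over $Q$. This gives
\[
\int_{\{\ell\le r\}}|v|^2\le Cr^2\log(2+r)\|v\|_\rho^2.
\]
Summing over dyadic $r$, we obtain for $0<\eps<\frac14$
\begin{equation}\label{hardy}
\Big\|\frac v\ell\min\Big(1,\frac1{\eps\ell}\Big)\Big\|\le CN\|v\|_\rho,\qquad N:=\log\frac1\eps.
\end{equation}

\head{Step 2: smoothing the pressure.}
By de Rham's theorem there is $P\in L^2_\loc$ with $L(\phi)=\int P\dv\phi$ for all compactly supported $\phi\in H^1$. Choose a maximal family of points $x_j$ such that the discs $B(x_j,\ell_j/100)$ are disjoint, where $\ell_j=\ell(x_j)$. Put $B_j=B(x_j,\ell_j/10)$ and $B_j^*=B(x_j,\ell_j/2)$. Write $i\sim j$ if $B_i$ meets $B_j$. Since $\ell$ is $1$-Lipschitz:
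\begin{itemize}
\item the discs $B(x_j,\ell_j/20)$ cover the plane, and the $B_j^*$ have bounded overlap;
\item $\ell$ is comparable to $\ell_j$ on $B_j^*$;
\item each $j$ has boundedly many neighbours $i\sim j$, and for these $B_i\subset B_j^*$.
\end{itemize}
Let $(\chi_j)$ be a smooth partition of unity subordinate to $(B_j)$, with $|\nabla\chi_j|\le C/\ell_j$.

Let $P_j$ be the mean of $P$ on $B_j^*$, and apply \eqref{BB} to $P-P_j$ on that disc. Since $\int_{B_j^*}\rho\le1$, the field $Y$ satisfies $\|Y\|_\rho\le C\|P-P_j\|_{L^2(B_j^*)}$. Evaluating $L(Y)$ gives
\[
\|P-P_j\|_{L^2(B_j^*)}\le Cp_j,\qquad p_j^2=\int_{B_j^*}|\nabla h|^2+\rho|h|^2,\qquad\sum_jp_j^2<\infty.
\]
We may enlarge the sequence $(p_j)$, keeping it square-summable, so that $0<p_i\le Cp_j$ whenever $i\sim j$. To do so, note that $(Ap)_j=\sum_{i\sim j}p_i$ defines a bounded operator on square-summable sequences, and apply $\sum_{n\ge0}(2\|A\|)^{-n}A^n$ to $(p_j+2^{-j})$. We then have $|P_i-P_j|\le Cp_j/\ell_j$ for $i\sim j$.

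Define the smooth functions
\[
\bar P=\sum_j\chi_jP_j,\qquad\sigma=\sum_j\chi_j\,p_j/\ell_j>0.
\]
They satisfy
\begin{equation}\label{sig}
P-\bar P\in L^2,\qquad\sigma\in L^2,\qquad\sigma\le\frac C\ell,\qquad|\nabla\bar P|+|\nabla\sigma|\le\frac{C\sigma}\ell,
\end{equation}
and $\sigma\to0$ at infinity. The functional
\[
\bar L(\phi)=L(\phi)-\int(P-\bar P)\dv\phi
\]
is continuous on $W$. We have $\bar L(v)=L(v)$, and $\bar L(\phi)=-\int\nabla\bar P\cdot\phi$ for compactly supported $\phi$.

\head{Step 3: truncating the pressure.}
Since $\nabla\bar P\in L^2$, we have $\liminf_{R\to\infty}\int_{\partial B_R}|\nabla\bar P|=0$. So for small $\eps$ there are $R\ge1/\eps$ and $c\in\R$ such that $(\bar P-c)^2+\sigma^2<\eps^2$ on $\partial B_R$. Let $g$ be smooth, with $g=0$ on $[0,\eps]$, $g=1$ on $[\sqrt\eps,\infty)$ and $0\le g'(s)\le C/(Ns)$. In $B_R$, define
\[
\theta=g\Big(\sqrt{(\bar P-c)^2+\sigma^2}\Big),\qquad\Theta=\int_0^{\bar P-c}g\big(\sqrt{\tau^2+\sigma^2}\big)\,d\tau.
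\]
Both functions vanish near $\partial B_R$, and we extend them by zero. In $B_R$ we have $\nabla\Theta=\theta\nabla\bar P+\beta\nabla\sigma$. The coefficient $\beta$ vanishes where $\sigma\ge\sqrt\eps$, and
\[
|\beta|\le\frac CN\int_0^\infty\frac{\sigma\,d\tau}{\max(\eps^2,\tau^2+\sigma^2)}\le\frac CN\min\Big(1,\frac\sigma\eps\Big).
\]
By \eqref{sig}, $\ell|\nabla\theta|$ obeys the same bound, and $\sigma/\eps\le C/(\eps\ell)$. Thus \eqref{hardy} shows that $\theta v$ is bounded in $W$. Since $\sigma>0$, we have $\theta=1$ on any given compact set for small $\eps$. Hence $\theta v\rightharpoonup v$ in $W$ as $\eps\to0$.

Finally, $\int\nabla\Theta\cdot v=0$, because $\Theta$ has compact support and $v$ is divergence-free. Using \eqref{sig} and \eqref{hardy} once more, we get
\[
|\bar L(\theta v)|=\Big|\int_{B_R}\beta\nabla\sigma\cdot v\Big|\le C\|v\|_\rho\,\|\sigma\mathbf 1_{\{\sigma<\sqrt\eps\}}\|\longrightarrow0.
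\]
Therefore $L(v)=\bar L(v)=0$.
\end{proof}

\end{document}
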